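# Thresholds for H-factors in randomly perturbed graphs, and the Johansson–Kahn–Vu conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many random edges must be added to an $n$-vertex graph of minimum degree $\alpha n$ to create an $H$-factor? We determine the threshold up to a constant factor for every graph $H$ and all but finitely many $\alpha$. The proof needs the threshold for arbitrary factors in the purely random model, which was conjectured by Johansson, Kahn and Vu in 2008. We prove their conjecture for all graphs and uniform hypergraphs.

## 1. Results

An *$F$-factor* is a set of vertex-disjoint copies of $F$ covering all vertices of the host. We write $|F|$ for the number of vertices of $F$, and always assume that it divides the order $n$ of the host. "Whp" means with probability tending to 1. Put
$$m_0(F)=\max_{J\subseteq F}\frac{e(J)}{|J|},\qquad m_1(F)=\max_{J\subseteq F,\ |J|\ge2}\frac{e(J)}{|J|-1}.$$

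Suppose $a>0$ and $m_1(F)\le a$. A nonempty set $U\subseteq V(F)$ is *tight* if it spans exactly $a(|U|-1)$ edges. In particular, singletons are tight. Define
$$s(F,a)=\max_{v\in V(F)}\ \min\{e(U): v\in U,\ |U|\ge2,\ U\text{ tight}\}.$$
We use the conventions $\min\emptyset=\infty$, $(\log n)^{1/\infty}=1$ and $n^{-1/0}=0$.

### Randomly perturbed graphs

Following Han, Morris and Treglown [11], the *perturbed threshold* $p(H,\alpha)$ is a function $p^*$ with two properties.

- If $p/p^*\to\infty$, then $G_n\cup G(n,p)$ whp has an $H$-factor for every sequence of $n$-vertex graphs with $\delta(G_n)\ge\alpha n$.
- If $p/p^*\to0$, then for some such sequence it whp has none.

It is 0 if no random edges are needed.

Kühn and Osthus [17] found the minimum degree above which no random edges are needed. Balogh, Treglown and Wagner [3] proved the upper bound $n^{-1/m_1(H)}$ for all $\alpha>0$, which is tight for $\alpha<1/|H|$. For larger $\alpha$, cliques were settled in [11] apart from finitely many values of $\alpha$. Those values were completed by Antoniuk, Kamčev, Reiher and Tukara [1, 2]. Cycles were treated by Böttcher, Parczyk, Sgueglia and Skokan [4]. To my knowledge, the problem for general $H$ has remained open.

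Let $h=|H|\ge2$. By the Hajnal–Szemerédi theorem we may assume $0<\alpha<1-1/h$. Set
$$r=\lceil 1/(1-\alpha)\rceil,\qquad \zeta=1-(r-1)(1-\alpha).$$
Let $K_\infty$ denote one vertex with a loop. Put $w_i=i/(i-1)$ for $2\le i<h$, and $w_\infty=1$. The *templates* are $K_r$ and the disjoint unions $K_i\sqcup K_j$ with $\alpha(w_i+w_j)<1$.

Call $\alpha$ *exceptional* if $\alpha=1-1/r$, or $\zeta h\in\mathbb Z$, or $\alpha(w_i+w_j)=1$ for some $i,j$. There are finitely many exceptional values, and they depend only on $h$.

For a graph $T$ and any map $\phi:V(H)\to V(T)$, let $H_\phi$ be the spanning subgraph of $H$ formed by the edges that are **not** mapped to edges or loops of $T$. Let $\mathbf i(\phi)=(|\phi^{-1}(x)|)_{x\in V(T)}$. A *colouring* is any map to $V(K_r)$, and its classes may be empty. We define three parameters.

- **Space.** Let $a$ be the minimum of $m_1(H_\phi)$ over colourings with a class of size less than $\zeta h$.
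- **Divisibility.** Let $b\ge0$ be least such that, for every template $T$, the vectors $\mathbf i(\phi)$ with $m_0(H_\phi)\le b$ generate the group of all vectors in $\mathbb Z^{V(T)}$ whose coordinate sum is divisible by $h$.
- **Local barrier.** If $a>0$, let $s$ be the maximum of $s(H_\phi,a)$ over all colourings with $m_1(H_\phi)\le a$. If $a=0$, let $s=\infty$.

**Theorem 1.** *For every graph $H$ and every non-exceptional $\alpha\in(0,1-1/h)$,*
$$p(H,\alpha)=\max\left\{n^{-1/a}(\log n)^{1/s},\ n^{-1/b}\right\}.$$

For example, let $H$ be $K_5$ minus an edge and let $2/5<\alpha<1/2$. Every partition of $H$ into two induced forests consists of an edge and a two-edge path. We get $a=s=1$ and $b<1$, so the threshold is $(\log n)/n$. Thus a logarithm can persist on a whole interval of $\alpha$, which does not happen for cliques. For $H=K_{1,2}$ and $1/3<\alpha<1/2$, divisibility dominates: $a=0$ and $b=1/2$.

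I make no claim at exceptional $\alpha$, where already for cliques different exponents occur [1, 2].

### Random graphs and hypergraphs

For a $k$-uniform hypergraph $F$ with at least one edge, where $k\ge2$, put
$$\tau_F(n)=n^{-1/m_1(F)}(\log n)^{1/s(F,m_1(F))}.$$
Johansson, Kahn and Vu [13, Conjecture 1.1 and Lemma 1.4] conjectured that $\tau_F$ is the threshold for an $F$-factor, for every graph $F$. They proved this for strictly 1-balanced graphs and hypergraphs, and up to a factor $n^{o(1)}$ in general. Gerke and McDowell [10] proved it for graphs with $s(F,m_1(F))=\infty$, and their method covers some further cases. Sharp thresholds are known for strictly 1-balanced graphs [5]. For general $F$, the theorem of Frankston, Kahn, Narayanan and Park [8] gives the upper bound $n^{-1/m_1(F)}\log n$.

**Theorem 2.** *Let $F$ be a $k$-uniform hypergraph with $h$ vertices and at least one edge. Then $\tau_F$ is a threshold for an $F$-factor in the binomial random $k$-uniform hypergraph.*

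*Moreover, there is $\varepsilon_h>0$ with the following property. Let $\mathcal N$ be a prescribed family of $h$-subsets of $[n]$ with maximum degree at most $\varepsilon_hn^{h-1}$. If $p/\tau_F\to\infty$, then whp there is an $F$-factor in which no copy has its vertex set in $\mathcal N$.*

### Origin of the ideas

The space parameter $a$ draws on the work of Freschi and Treglown [9] on ordered graphs. They read off a tiling threshold from the ways in which $H$ can be coloured, using three tests:

- bottlegraphs control space;
- flexible colourings move vertices between classes;
- in the absence of a local barrier, some vertex of $H$ can be played by an arbitrary host vertex.

Our parameters $a,b,s$ resemble these three tests, with each colouring charged for the random edges it needs. The third also has an analogue in the proof of Theorem 2. We single out the vertex of $F$ whose role is easiest to fill, and give that role to all leftover vertices.

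The lattice view of divisibility is from Keevash and Mycroft [14], and Lang [18] gives a general deterministic theory of the three barriers. Contracting dense subgraphs appears in [10]. The coupling in Section 3.5 is Riordan's [20], and it was combined with spread measures in [19]. The main new step is to construct the spread measure *after* exposing the contracted subgraphs, and to control the coupling in that conditioned space.

## 2. Tools

We use the inequalities of Chernoff, Harris and Janson (see [12]), the Efron–Stein inequality, and the following results. A random subset $A$ of a finite set $Z$ is *$q$-spread* if $\Pr(S\subseteq A)\le q^{|S|}$ for all $S\subseteq Z$.

**(T1)** [8]. There is an absolute constant $K_0$ such that, if $\mathcal F\subseteq2^Z$ supports a $q$-spread distribution, then a binomial random subset of $Z$ of density $\min\{1,K_0q\log|Z|\}$ contains a member of $\mathcal F$ whp as $|Z|\to\infty$.

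**(T2)** [19, Theorem 1.10, with two parts]. There is $\rho_0>0$ such that, for large $m$, every bipartite graph with parts of size $m$ and minimum degree at least $(1-\rho_0)m$ has an $O(1/m)$-spread distribution on its perfect matchings.

**(T3)** (Azuma's inequality for permutations.) Suppose a function of boundedly many independent uniform permutations of $[n]$ changes by $O(1/n)$ under a transposition. Then it is within $n^{-1/3}$ of its mean with probability $1-\exp(-\Omega(n^{1/3}))$.

**(T4)** (Komlós [15].) Let $B$ be complete $r$-partite, with $r-1$ classes of size $y$ and one of size $z\le y$. For every $\varepsilon>0$, every sufficiently large graph $R$ with $\delta(R)\ge(1-y/|B|)|R|$ has disjoint copies of $B$ covering all but $\varepsilon|R|$ vertices.

A tuple of disjoint sets is *$(\varepsilon,\delta)$-super-regular* if every two of its sets form an $\varepsilon$-regular pair, and each vertex is adjacent to at least a proportion $\delta$ of each other set.

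**(T5)** (Blow-up lemma [16].) For all $r,\delta$ there is $\varepsilon>0$ such that every $(\varepsilon,\delta)$-super-regular $r$-tuple of large sets of equal size has a $K_r$-factor whose cliques meet every set.

We also use the degree form of the regularity lemma, the slicing and counting lemmas, and two standard facts. Changing a proportion $\gamma$ of the vertices of a pair worsens its regularity parameter from $\varepsilon$ to $O(\varepsilon+\sqrt\gamma)$. A bipartite graph with edge density $\rho+o(1)$ and 4-cycle density $\rho^4+o(1)$ is $o(1)$-regular (the bipartite form of [6]; see also [7]).

The notation $\tilde O$ hides powers of $\log n$.

## 3. The upper bound in Theorem 2

In this section $a=m_1(F)$ and $s=s(F,a)$. Fix $\eta>0$, and put
$$p=Ln^{-1/a},\qquad L=C(\log n)^{1/s},$$
where $C=C(F,\eta)$ is large. **Constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on $F$ and $\eta$, but not on $C$.**

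We use a labelled model. For each $f\in E(F)$, declare each injection $f\to[n]$ *open* independently with probability $p$. A *copy* of $U\subseteq V(F)$ is an injection $U\to[n]$ whose restriction to every edge inside $U$ is open. The images of the open injections form a binomial hypergraph of density at most $k!\,e(F)p$. It therefore suffices to find the required factor in the labelled model with probability at least $1-\eta-o(1)$.

### 3.1 Cells and good copies

For nonempty $U\subseteq V(F)$, let $\operatorname{def}(U)=|U|-1-e(U)/a\ge0$. If $U\cap U'\ne\emptyset$, then
$$\operatorname{def}(U\cup U')+\operatorname{def}(U\cap U')\le\operatorname{def}(U)+\operatorname{def}(U').$$
So intersecting tight sets have tight union and intersection. In particular, a nonempty subset $T$ of a tight set lies in a unique smallest tight set $\overline T$.

Fix a vertex $v$ attaining the maximum in the definition of $s$. Then
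$$\text{every tight }U\ni v\text{ with }|U|\ge2\text{ has }e(U)\ge s.\tag{1}$$
If $s=\infty$, this means that there is no such $U$.

The *cells* are $\{v\}$ and the maximal tight subsets of $V(F)\setminus\{v\}$. They partition $V(F)$. Let $\ell$ be their number. An edge is *inner* if it lies in a cell, and *crossing* otherwise.

For a nonempty set $S$ of cells, let $\operatorname{cr}(S)$ count the crossing edges inside $\bigcup S$. Since cells are tight, $\operatorname{def}(\bigcup S)=|S|-1-\operatorname{cr}(S)/a$. By maximality of the cells,
$$\operatorname{cr}(S)\le a(|S|-1),\quad\text{and equality with }|S|\ge2\text{ forces }\{v\}\in S.\tag{2}$$

For a cell $B$ put $D_B=L^{e(B)}$, so that $n^{|B|}p^{e(B)}=nD_B$. Let $D=\prod_BD_B$.

Expose the injections of all inner edges. Let $K=K(F,\eta)$ be large. Call a copy $\theta$ of a cell $B$ *good* if, for every nonempty $U\subseteq B$, at most
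$$Kn^{-\operatorname{def}(U)}L^{e(B)-e(U)}\tag{3}$$
copies of $B$ agree with $\theta$ exactly on $U$. Let $\mathcal C_B$ be the set of good copies.

**Lemma 3.** *With probability at least $1-\eta-o(1)$, the following hold for every cell $B$.*

- **(G1)** *Every set of at least $n/(2h^2)$ vertices contains $\Omega(nD_B)$ good copies of $B$.*
- **(G2)** *For nonempty $T\subseteq B$, every map $T\to[n]$ extends to $O(D_BL^{-e(\overline T)})$ good copies. In particular, $|\mathcal C_B|=O(nD_B)$.*

*Proof.* Singleton cells are trivial, so let $|B|\ge2$. A fixed set as in (G1) contains $\Omega(nD_B)$ copies in expectation. Every $U\subseteq B$ that spans an edge satisfies $n^{|U|}p^{e(U)}\ge nL$. By Janson's inequality, the count is less than half its mean with probability $\exp(-\Omega(nL))$. For large $C$, a union bound handles all sets.

Given that $\theta$ is a copy, the expected number of copies agreeing with it exactly on $U$ is at most
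$$n^{|B|-|U|}p^{e(B)-e(U)}=n^{-\operatorname{def}(U)}L^{e(B)-e(U)}.$$
So the expected number of copies that are not good is at most $2^hnD_B/K$. Markov's inequality gives (G1) when $K$ is large.

If $U$ is not tight, then (3) is less than 1 for large $n$. Hence two good copies that agree on $T$ agree exactly on a tight set, and this set contains $\overline T$. Summing (3) over such sets gives (G2). ∎

### 3.2 A spread distribution

Let $Z$ be the set of injections $V(F)\to[n]$ whose restriction to every cell is good. No condition is imposed on crossing edges. Put $m=n/h$. Let $\mathcal F$ consist of the $m$-subsets of $Z$ whose images partition $[n]$ and do not belong to $\mathcal N$.

**Lemma 4.** *With probability at least $1-\eta-o(1)$, properties (G1) and (G2) hold and $\mathcal F$ supports an $O(n^{1-\ell}/D)$-spread distribution.*

*Proof.* Suppose (G1) and (G2) hold. A *skeleton* is an injection $V(F)\setminus\{v\}\to[n]$ that is good on each of its cells. Choose $m'=\lfloor(1+\frac1{2h})m\rfloor$ skeletons in turn, each uniformly among those disjoint from the earlier ones.

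At least $m/2$ vertices are always unused. Splitting them into $\ell-1$ nearly equal sets and applying (G1) shows that each step has $\Omega(n^{\ell-1}D)$ choices. Thus any $j$ given skeletons are all chosen with probability at most
$$\big(O(n^{2-\ell}/D)\big)^j.\tag{4}$$

A skeleton *clashes* with a vertex $x$ if its image together with $x$ belongs to $\mathcal N$. Take $\rho>0$ small in terms of $h$, and set $\varepsilon_h=\rho^2/h!$. Call the run *successful* if

- every vertex clashes with at most $\rho n$ chosen skeletons, and
- at most $2\rho n$ chosen skeletons clash with more than $\rho n$ vertices.

The labelled model, properties (G1) and (G2), and the procedure are all invariant under permutations of $[n]$. So, averaged over the inner outcomes satisfying (G1) and (G2), the output is a uniformly random sequence of injections with disjoint images.

A uniform injection clashes with a given vertex with probability at most $\rho^2$. It therefore clashes with more than $\rho n$ vertices with probability at most $\rho$. By (T3), the averaged probability of success is $1-o(1)$. Hence, apart from inner outcomes of total probability $o(1)$, the conditional probability of success is at least $1/2$.

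Fix such an inner outcome and condition on success. This at most doubles (4). Since $2\rho n\le m'-m$, we can keep $m$ skeletons that each have at most $\rho n$ clashes. Exactly $m$ vertices lie outside them. The bipartite graph of non-clashing pairs between these skeletons and vertices has minimum degree at least $(1-h\rho)m$.

Choose a perfect matching of this graph by (T2), and let each matched vertex play the role of $v$. The result is a member of $\mathcal F$. Multiplying (4) by $(O(1/n))^j$ gives the claimed spread. ∎

Fix an inner outcome as in Lemma 4 for the rest of the section. By (T1), for some
$$\pi=\Theta(n^{1-\ell}D^{-1}\log n),$$
a binomial random subset $W\subseteq Z$ of density $\pi$ whp contains a member of $\mathcal F$. It remains to couple $W$ with the crossing edges so that whp every element of $W$ is a copy of $F$.

### 3.3 The local structure of W

For $\chi,\chi'\in Z$, write $\chi\sim_B\chi'$ if some good copy of $B$ agrees with $\chi$ at some vertex of $B$ and with $\chi'$ at some vertex of $B$.

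A *ring* is a cyclic sequence $\chi_1,\dots,\chi_j$ in $W$, with $j\ge2$, such that $\chi_i\ne\chi_{i+1}$ and $\chi_i\sim_{B_i}\chi_{i+1}$ for **distinct** cells $B_1,\dots,B_j$. Non-consecutive terms may coincide. Note that $j\le h$.

**Lemma 5.** *Whp the following hold.*

- **(W1)** *For all $u\in V(F)$ and $x\in[n]$, only $O(\log n)$ elements $\chi\in W$ have $\chi(u)=x$.*
- **(W2)** *Any two rings with a common member have the same set of members.*

*Proof.* By (G2), the count in (W1) has mean $O(\pi n^{\ell-1}D)=O(\log n)$. Chernoff's inequality and a union bound give (W1).

For (W2), regard $Z$ as a subset of $\prod_B\mathcal C_B$. Each coordinate has $\tilde O(n)$ possible values. By (G2), once the $B$-coordinate of $\chi$ is known, the relation $\chi\sim_B\chi'$ leaves $\tilde O(1)$ values for the $B$-coordinate of $\chi'$. So in a first-moment count, each distinct element contributes $\tilde O(\pi n^\ell)=\tilde O(n)$, and each coordinate constrained in this way contributes $\tilde O(1/n)$.

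A ring of length $j$ has at most $j$ distinct members. It has $j$ constrained coordinates, because its cells are distinct. The expected number of rings is therefore $\tilde O(1)$.

Suppose a second ring has members both inside and outside a first ring. Follow it from a point where it leaves the first ring. Stop just before it reaches an element already seen, either in the first ring or on this walk. Each new element is related to its predecessor, and so contributes $\tilde O(1)$. The last new element is also related to an earlier element through a different cell, which gives a further factor $\tilde O(1/n)$. The expected number of these configurations is thus $o(1)$. ∎

By (W2), being equal or lying on a common ring is an equivalence relation on $W$. Its classes have size at most $h$.

### 3.4 The main estimate

For $\psi\in Z$, let $E_\psi$ be the set of crossing edges $f$ such that $\psi|_f=\chi|_f$ for some $\chi\in W$. We call such a $\chi$ a *supplier* of $f$.

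**Lemma 6.** *Suppose (W1) and (W2) hold, and $C$ and $n$ are large. Then every $\phi\in W$ satisfies*
$$\sum_\psi2\pi p^{-|E_\psi|}\le\frac12,$$
*where the sum is over all $\psi\in Z$ that agree with $\phi$ on some crossing edge.*

*Proof.* Fix a set $E$ of crossing edges and an edge $f_0\in E$. Let $N$ count the $\psi$ with $E_\psi=E$ and $\psi|_{f_0}=\phi|_{f_0}$. There are $O(1)$ choices of $(E,f_0)$, so it suffices to prove
$$N\pi p^{-|E|}=O(1/C)+o(1).$$

Let $I$ be the bipartite incidence graph between the cells and $E$, in which a cell is joined to the edges it meets. Let $\kappa$ be its number of components, including isolated cells.

If $\psi$ is known at one vertex of a cell, (G2) leaves $\tilde O(1)$ choices on that cell. If it is known at one vertex of $f\in E$, (W1) leaves $O(\log n)$ choices on $f$. Each component other than that of $f_0$ needs one freely chosen starting vertex. Hence $N=\tilde O(n^{\kappa-1})$, and
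$$N\pi p^{-|E|}=\tilde O\big(n^{\kappa-\ell+|E|/a}\big).$$

Applying (2) to each component gives $|E|\le a(\ell-\kappa)$. If this is strict, we are done. Otherwise (2) shows that every component containing a member of $E$ contains $\{v\}$. So there is just one such component, and its set $S$ of cells satisfies
$$|E|=a(|S|-1).\tag{5}$$

*Splitting $E$ into pieces.* Take the equivalence relation on $E$ generated by lying on a common cycle of $I$. Call its classes $P_1,\dots,P_g$ *pieces*, and let $S_i$ be the set of cells met by $P_i$.

We claim that the incidence graph between $S$ and the pieces is a tree. It is connected. Also, for any cell $B$, each piece lies within one component of $I-B$. A cycle $\dots,P,B,P',\dots$ would therefore connect $P$ to $P'$ in $I-B$. An edge of $P$ and an edge of $P'$ that meet $B$ would then lie on a common cycle of $I$, a contradiction.

Consequently $\sum_i(|S_i|-1)=|S|-1$. By (2) and (5), for each $i$ we have $|P_i|=a(|S_i|-1)$ and $\{v\}\in S_i$. By the tree property, different sets $S_i$ share no other cell.

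For $B\in S$, let $T_B$ be the set of vertices of $B$ covered by $E$. The set $U_i=\bigcup_{B\in S_i}\overline{T_B}$ spans at least
$$|P_i|+\sum_{B\in S_i}e(\overline{T_B})=a(|U_i|-1)$$
edges. So $U_i$ is tight and spans exactly this many edges. It contains $v$ and has at least two vertices. By (1), $s$ is finite and this number of edges is at least $s$. Summing over $i$ gives
$$w:=|E|+\sum_{B\in S}e(\overline{T_B})\ge gs.\tag{6}$$

*Counting suppliers.* For each $\psi$ counted by $N$, choose suppliers $\chi_f$ for $f\in E$, with $\chi_{f_0}=\phi$. If $f$ and $f'$ both meet $B$, then $\psi|_B$ witnesses $\chi_f\sim_B\chi_{f'}$. Thus the suppliers around a cycle of $I$ are either all equal or form a ring after consecutive repetitions are merged. By (W2), all suppliers of one piece lie in one equivalence class of $W$.

There are therefore $O(1)$ choices for the suppliers of the piece containing $f_0$. These determine $\psi(v)$. Each other piece has an edge containing $v$. By (W1), its supplier has $O(\log n)$ choices, and the remaining suppliers of that piece then have $O(1)$ choices.

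The suppliers determine $\psi$ on every $T_B$. By (G2),
$$N=O\Big((\log n)^{g-1}\prod_{B\in S}D_BL^{-e(\overline{T_B})}\prod_{B\notin S}nD_B\Big).$$
By (5), $p^{-|E|}=n^{|S|-1}L^{-|E|}$. Together with (6), this gives
$$N\pi p^{-|E|}=O\big((\log n)^gL^{-w}\big)=O(C^{-gs})=O(1/C).\qquad∎$$

### 3.5 The coupling

Let $e^*$ be the number of crossing edges, and put
$$\beta=2\pi p^{-e^*}=O\big(n^{-\operatorname{def}(V(F))}L^{-e(F)}\log n\big).$$
Then $\beta\le1$. This is clear if $V(F)$ is not tight, and otherwise follows from (1).

Give each $\phi\in Z$ an independent coin with success probability $\beta$. Let $A_\phi$ be the event that this coin succeeds and $\phi|_f$ is open for every crossing edge $f$. Then $\Pr(A_\phi)=2\pi$.

Process the elements of $Z$ in a fixed order. At $\phi$, let $\pi_\phi$ be the probability of $A_\phi$ given the history.

- If $\pi_\phi\ge\pi$, then with probability $\pi/\pi_\phi$ test $A_\phi$, revealing only whether it holds. Put $\phi$ in $W$ if it is tested and holds.
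- If $\pi_\phi<\pi$, put $\phi$ in $W$ with probability $\pi$, without testing.

Each element enters $W$ with conditional probability $\pi$, so $W$ has the required binomial distribution.

To bound $\pi_\phi$, fix all the variables belonging to earlier positive tests. The remaining variables carry a product measure $\Pr'$. Consider the earlier negative tests. Let $Y_0$ be the event that those sharing no unfixed variable with $A_\phi$ are negative, and let $Y_1$ be the event that the others are negative. Since $A_\phi$ and $Y_0$ are independent,
$$\pi_\phi\ge{\Pr}'(A_\phi\cap Y_1\mid Y_0)\ge2\pi\Big(1-\sum_\psi{\Pr}'(A_\psi\mid A_\phi\cap Y_0)\Big),$$
where $\psi$ ranges over the tests in $Y_1$. By Harris's inequality, each summand is at most $\Pr'(A_\psi\mid A_\phi)$.

Suppose the final set $W$ satisfies (W1) and (W2), and contains $\phi$. It also contains all earlier positively tested elements. Hence
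$${\Pr}'(A_\psi\mid A_\phi)\le\beta p^{e^*-|E_\psi|}=2\pi p^{-|E_\psi|}.$$
Lemma 6 now gives $\pi_\phi\ge\pi$. So $\phi$ entered $W$ through a positive test, and is a copy of $F$.

Thus whp $W$ both consists of copies of $F$ and contains a member of $\mathcal F$. This proves the upper bound in Theorem 2, including the assertion about $\mathcal N$. ∎

## 4. Lower bounds

**Lemma 7.** *Let $a>0$ and $1\le s<\infty$. Let $\mathcal J$ be a finite family of $k$-uniform hypergraphs $J$ with $m_1(J)=a$ and $e(J)=a(|J|-1)\le s$. If $p=o(n^{-1/a}(\log n)^{1/s})$, then for each fixed $\eta>0$, whp at least $n^{1-\eta}$ vertices lie in no copy of a member of $\mathcal J$.*

*Proof.* By monotonicity, assume $p=Ln^{-1/a}$ with $1\le L^s=o(\log n)$. Let $X$ count the vertices in question. Harris's inequality gives $\mathbb EX\ge n\exp(-O(L^s))=n^{1-o(1)}$.

Adding an edge changes $X$ by at most a constant times the number of copies through that edge. By the Efron–Stein inequality, $\operatorname{Var}X$ is at most a constant times the expected number of ordered pairs of copies, possibly equal, that share an edge.

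The intersection $J'$ of such a pair has $e(J')\le a(|J'|-1)$. So their union $J''$ has $e(J'')\ge a(|J''|-1)$. Hence $\operatorname{Var}X=\tilde O(n)$, and Chebyshev's inequality finishes the proof. ∎

**Lower bound in Theorem 2.** Let $a=m_1(F)$, $s=s(F,a)$ and $p=o(\tau_F)$. If $s<\infty$, every vertex of $F$ lies in a tight set spanning between 1 and $s$ edges, so Lemma 7 rules out a factor. If $s=\infty$, a subgraph attaining $m_1(F)$ has $o(n)$ copies in expectation, whereas a factor needs $n/h$ of them. Theorem 2 is proved. ∎

**Lower bound in Theorem 1.** From now on, $a,b,s$ are the parameters of Theorem 1. We take $G$ to be a blow-up of a template, in which ordinary vertices become independent sets and looped vertices become cliques. A copy of $H$ in $G\cup G(n,p)$ defines a map $\phi$ to the template, and all edges of $H_\phi$ must be random. It suffices to treat the following three cases.

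*Space: $a>0$ and $p=o(n^{-1/a})$.* Blow up $K_r$ with $r-1$ classes of size $\lfloor(1-\alpha)n\rfloor$ and a last class of size $\zeta n+O(1)$. Then $\delta(G)\ge\alpha n$.

Since $\zeta h\notin\mathbb Z$, any factor has $\Omega(n)$ copies with fewer than $\zeta h$ vertices in the last class. Each contains a subgraph $J$ of $G(n,p)$ with $|J|\ge2$ and $e(J)\ge a(|J|-1)$. The expected number of such subgraphs on at most $h$ vertices is $o(n)$. So whp there is no factor.

*Local barrier: $a>0$, $s<\infty$ and $p=o(n^{-1/a}(\log n)^{1/s})$.* Use the same $G$. For some $\eta>0$, whp $G(n,p)$ has at most $n^{1-2\eta}$ subgraphs $J$ with $2\le|J|\le h$ and $e(J)>a(|J|-1)$. So in any factor, the copies with $m_1(H_\phi)>a$ cover at most $hn^{1-2\eta}$ vertices.

By the definition of $s$, every other vertex lies in a subgraph $J$ of $G(n,p)$ with $m_1(J)=a$ and $e(J)=a(|J|-1)\le s$. By Lemma 7, whp this is impossible.

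*Divisibility: $b>0$ and $p=o(n^{-1/b})$.* By minimality of $b$, there is a template $T$ for which the vectors $\mathbf i(\phi)$ with $m_0(H_\phi)<b$ generate a group $\Lambda$ that misses some difference $\mathbf e_x-\mathbf e_y$ of unit vectors.

If $T=K_r$, blow it up evenly. If $T=K_i\sqcup K_j$, divide the vertices between the components in the ratio $w_i:w_j$, and blow up each evenly. In both cases the minimum degree exceeds $\alpha n$ by $\Omega(n)$. After moving at most one vertex between the classes $x$ and $y$, the vector of class sizes is outside $\Lambda$.

Whp $G(n,p)$ contains no graph $J$ with $|J|\le h$ and $m_0(J)\ge b$. Then every copy of $H$ has its vector in $\Lambda$, so there is no factor. ∎

## 5. The upper bound in Theorem 1

If $F$ is edgeless, put $\tau_F=0$. The second assertion of Theorem 2 then holds with no random edges, as follows by applying it to $K_h$ with $p=1$. We freely expose $G(n,p)$ in boundedly many independent rounds, each of density $\Omega(p)$.

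### 5.1 Balanced tuples

**Lemma 8.** *For every $\delta>0$ there is $\varepsilon>0$ with the following property. Let $\phi$ be a colouring and $F=H_\phi$. Let $(A_1,\dots,A_r)$ be $(\varepsilon,\delta)$-super-regular in $G$, with all sets of size $t$, where $h\mid t$. If $p/\tau_F(t)\to\infty$, or if $F$ is edgeless, then $G$ together with random edges of density $p$ whp has an $H$-factor on $\bigcup A_i$.*

*Proof.* Choose $\varepsilon\ll\gamma\ll\delta,1/h$, and put $\delta'=(\delta/2)^h$. Call an $h$-subset of $A_i$ *rich* if it has at least $\delta't$ common $G$-neighbours in each other $A_j$.

Each vertex lies in $O(\varepsilon)t^{h-1}$ non-rich sets. Indeed, start with that vertex and add the others one at a time. At each step, all but $r\varepsilon t$ choices retain a proportion $\delta/2$ of each current common neighbourhood.

By Theorem 2, in a first round each $A_i$ whp has a partition into $h$-sets that each span a copy of $F$. Choose such a partition $\mathcal P_i$ uniformly. By symmetry, conditional on existence, the $\mathcal P_i$ are independent uniformly random partitions into $h$-sets.

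Form an auxiliary graph on $\bigcup\mathcal P_i$ by joining sets from different partitions when they are completely joined in $G$. Whp it has the following three properties.

1. At most $\gamma t/h$ members of each $\mathcal P_i$ are non-rich.
2. Each pair $(\mathcal P_i,\mathcal P_j)$ is $\gamma$-regular.
3. Every rich subset of $A_i$ is completely joined to at least a proportion $(\delta')^h/2$ of each other $\mathcal P_j$.

Properties 1 and 3 follow from (T3), with a union bound for 3. For property 2, let $d_{ij}$ be the density of $(A_i,A_j)$. Apply the counting lemma to $K_{h,h}$ and $K_{2h,2h}$, and then (T3). The auxiliary pair has edge density $d_{ij}^{h^2}+O(\varepsilon)$ and 4-cycle density $d_{ij}^{4h^2}+O(\varepsilon)$, so it is $\gamma$-regular.

In each $\mathcal P_i$, dissolve $\lceil\gamma t/h\rceil$ members, including all non-rich ones. Use a second round and Theorem 2 to repartition their union into rich sets spanning $F$. Here $\mathcal N$ is the family of non-rich sets, and its degree condition holds because $\varepsilon\ll\gamma$.

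The new auxiliary graph is $(O(\sqrt\gamma),(\delta')^h/4)$-super-regular. By (T5), it has a $K_r$-factor. Each clique consists of $r$ copies of $H_\phi$ that are completely joined to each other. These contain $r$ disjoint copies of $H$: the $j$th takes colour class $i$ from the copy in $A_{i+j}$, with indices modulo $r$. ∎

### 5.2 Completing the proof

Let $\delta(G)\ge\alpha n$, and let $p$ be asymptotically larger than the function in Theorem 1. If that function is 0, every graph $H_\phi$ used below is edgeless, so no random edges are needed.

Fix a colouring $\phi_1$ attaining $a$, with a class of size $\sigma<\zeta h$. Fix a colouring $\phi_2$ attaining $s$, taking $\phi_2=\phi_1$ if $a=0$. Then
$$\tau_{H_{\phi_2}}(n)=O\big(n^{-1/a}(\log n)^{1/s}\big).\tag{7}$$

Since $\zeta<1/r$, we can choose positive integers $y>z$ such that $\zeta'=z/((r-1)y+z)$ lies strictly between $\sigma/h$ and $\zeta$. Put $\xi=(1-\zeta')/(r-1)$. Then
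$$1-\alpha<\xi<\frac{h-\sigma}{(r-1)h}.\tag{8}$$
Choose $\varepsilon\ll d\ll\gamma$, with $\gamma$ small in terms of $H,\alpha,y,z$. Put $M=(r-1)h(h-r\sigma)$, a positive integer.

**Step 1: partition $G$ into super-regular tuples.** The regularity lemma gives a reduced graph $R$ of large bounded order with $\delta(R)\ge(\alpha-2d)|R|$. Its edges are $\varepsilon$-regular pairs of density at least $d$.

By (8) and (T4), all but $\varepsilon|R|$ clusters are covered by disjoint complete $r$-partite graphs with class sizes $y,\dots,y,z$. Move the other clusters to the exceptional set $V_0$. Now $\delta(R)\ge(\alpha-3d)|R|$.

In each of these $r$-partite graphs, split every cluster of a large class into $z$ equal *parts*, and every cluster of the small class into $y$ equal parts. Put rounding remainders in $V_0$. Each class now has $yz$ parts. Group them into $r$-tuples, whose sizes are in the proportions $(\xi,\dots,\xi,\zeta')$. Let $R^*$ be the graph on all parts, with adjacency inherited from $R$.

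Move to $V_0$ each vertex adjacent to less than a proportion $d/2$ of some other part of its tuple. Each part loses a proportion $O(\varepsilon)$, and $|V_0|=O(\varepsilon)n$.

A tuple *accepts* $x\in V_0$ if $x$ is adjacent to at least a proportion $d$ of each of some $r-1$ of its parts. If it does not accept $x$, then $x$ is adjacent to at most a proportion
$$1-\xi-\zeta'+2d<\alpha-\zeta'+2d$$
of the tuple. So at least a proportion $\zeta'/2$ of the tuples accept $x$.

Distribute $V_0$ greedily among accepting tuples, so that each grows by a proportion $O(\varepsilon)$. Put each vertex in the part outside the $r-1$ parts that witness acceptance.

The parts now partition $V(G)$. Adjacent parts of $R^*$ form $O(\sqrt\varepsilon)$-regular pairs of density at least $d/2$. Each tuple is $(O(\sqrt\varepsilon),d/3)$-super-regular, with proportions within $O(\varepsilon)$ of $(\xi,\dots,\xi,\zeta')$.

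We record an embedding estimate. Fix $\phi:V(H)\to V(R^*)$, and in each part $A$ fix a subset of size at least $\gamma|A|/3$. By the counting lemma, $\Omega(n^h)$ injections into these subsets follow $\phi$ and map all edges outside $H_\phi$ into $G$. By Janson's inequality, the probability that the random edges complete none of them to a copy of $H$ is at most
$$\exp\Big(-\Omega\big(\min_{J\subseteq H_\phi,\ e(J)>0}n^{|J|}p^{e(J)}\big)\Big).\tag{9}$$
This is $o(1)$ if $m_0(H_\phi)\le b$, and $e^{-\omega(n)}$ if $m_1(H_\phi)\le a$. If $H_\phi$ is edgeless, the failure probability is 0.

**Step 2: make all part sizes divisible by $M$.** Let $\Lambda$ be generated by the vectors $\mathbf i(\phi)$ of the maps $\phi:V(H)\to V(R^*)$ with $m_0(H_\phi)\le b$. We claim that $\mathbf e_A-\mathbf e_{A'}\in\Lambda$ for all parts $A,A'$.

Since $\delta(R)>(1-\frac1{r-1})|R|$, every edge of $R^*$ lies in a $K_r$. The definition of $b$, applied to this template, proves the claim for adjacent parts. It therefore holds within each component.

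Now consider two components. They correspond to components of $R$. Let $i,j$ be their clique numbers, replacing any value at least $h$ by $\infty$. By Turán's theorem, or trivially for the value $\infty$, these components of $R$ have at least $w_i\delta(R)$ and $w_j\delta(R)$ vertices. Hence $(\alpha-3d)(w_i+w_j)\le1$. As $\alpha$ is non-exceptional and $d$ is small, $K_i\sqcup K_j$ is a template.

Every map from $V(H)$ to this template lifts to cliques in the two components without enlarging $H_\phi$. Vertices sent to a loop are sent injectively into a $K_h$. By the definition of $b$, the group $\Lambda$ thus contains a vector supported on these two components, with coordinate sums $1$ and $-1$ on them. Combining it with differences inside the components proves the claim.

The group $\Lambda$ also contains a vector with coordinate sum $h$. Since $h\mid n$, the vector of part sizes belongs to $\Lambda$. Write it as $\sum c_\phi\mathbf i(\phi)$ in terms of the generators, and let $c'_\phi\in\{0,\dots,M-1\}$ be the residue of $c_\phi$ modulo $M$.

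For each $\phi$, remove $c'_\phi$ copies of $H$ following $\phi$, with all removed copies disjoint. Their total number is bounded, so (9) finds them whp, using a fresh round for each. All remaining part sizes are divisible by $M$.

**Step 3: balance each tuple.** Consider a tuple $(A_1,\dots,A_r)$ with current sizes $n_1,\dots,n_r$ and total size $N$. Let $t=M\lfloor\gamma N/M\rfloor$.

Place the class of size $\sigma$ of $\phi_1$ in position $i$, and rotate the other classes through the other $r-1$ positions. The vectors of these $r-1$ colourings sum to
$$\mathbf u_i=(h-\sigma)\mathbf 1-(h-r\sigma)\mathbf e_i.$$
We have $(n_1,\dots,n_r)-t\mathbf 1=\sum_ic_i\mathbf u_i$, where
$$c_i=\frac1{h-r\sigma}\left(\frac{(h-\sigma)(N-rt)}{(r-1)h}-(n_i-t)\right).$$
These numbers are integers by the choice of $M$. They are positive by (8), since $n_i\le(\xi+O(\varepsilon))N$ and $\gamma$ is small.

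Reserve $\lfloor t/2\rfloor$ vertices in each $A_i$, so that every vertex in the other parts of the tuple has at least $dt/12$ neighbours among them. A random choice works by Chernoff's inequality.

Expose a new round. By (9) and a union bound over at most $2^n$ choices, whp all subsets of the $A_i$ of size at least $t/2$ together contain a copy of $H$ following any prescribed permutation of $\phi_1$.

Greedily remove the copies prescribed by $\sum c_i\mathbf u_i$, avoiding the reserved vertices. This is possible because at least $t/2$ unreserved vertices remain in every part throughout. Exactly $t$ vertices are left in each part.

**Step 4: finish.** By slicing and the choice of the reserved sets, each remaining tuple is $(O(\sqrt\varepsilon/\gamma),d/12)$-super-regular. Its sets have equal size $t=\Theta(n)$, and $h\mid t$. By (7), Lemma 8 applies with $\phi_2$ and a fresh round of random edges. There are boundedly many tuples, so whp all of them have $H$-factors.

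Together with the copies removed in Steps 2 and 3, these form an $H$-factor of $G\cup G(n,p)$. This proves Theorem 1. ∎
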